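# Conformal nets, hypercontractivity and bounded conformally flat disk algebras in dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in every dimension $d\ge3$, conformal nets of von Neumann algebras correspond bijectively to unitary Euclidean conformal field theories whose structure constants grow at most exponentially. An equivalent condition is that one binary operation of the associated conformally flat $d$-disk algebra be bounded. In this case every operation with sufficiently small disks is a contraction on the Hilbert space, and the required smallness does not depend on the theory. The proof rests on a hypercontractive inequality valid in every conformal net. No stress tensor, phase space condition or discreteness of the spectrum is assumed.

## Introduction

A unitary conformal field theory (CFT) has two standard local descriptions. The Euclidean one consists of a space $V$ of local operators and their products
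$$Y(v_1,x_1;\dots;v_n,x_n),\qquad v_i\in V,\ x_i\in\mathbb R^d .$$
It underlies the conformal bootstrap [KQR] and higher-dimensional vertex algebras [Mo3]. The Lorentzian one is a *conformal net*, which assigns a von Neumann algebra $\mathcal A(O)$ to each double cone $O$.

Moriwaki organized the Euclidean products into algebras over the operad $\mathbb{CE}_d$ of conformal embeddings of disks, and asked when they are bounded on Hilbert spaces. For the Heisenberg vertex algebra he isolated a suboperad acting boundedly on each finite-particle space [Mo1]. For the free scalar in $d\ge3$ he showed that some operations are unbounded on Fock space [Mo2].

For chiral theories, boundedness is exactly what links the two descriptions. Building on [CKLW], Henriques and Tener proved that every chiral conformal net comes from a unitary vertex operator algebra, and that a vertex operator algebra comes from a net if and only if certain insertion operators are bounded [HT1, HT2, HT3]. Their method uses the semigroup of annuli, which has no counterpart for $d\ge3$.

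The aim of this paper is to establish such a correspondence for all $d\ge3$, without holomorphicity.

| | Conformal net | Disk algebra |
|---|---|---|
| state | $\xi_A=\Delta^{1/4}A\Omega$ | $v\in H$ |
| shrinking | $A\mapsto A^{(r)}$ | $v\mapsto r^Dv$ |
| insertion | $e^{-sD}A^{(r)}e^{-sD}$ | binary operation |

### 0.1. Disk algebras and boundedness

A unitary CFT (Definition 1.3) gives a $\mathbb{CE}_d$-algebra $\rho$ on a dense subspace of its Hilbert space $H$. Let $D$ be the dilation operator and $P_E$ its spectral projection for $[0,E]$. Put $\Phi(v,x)w=Y(v,x;w,0)$ and fix a unit vector $p\in\mathbb R^d$. In Section 3 we attach a unitary CFT to every conformal net.

**Theorem A.** *Let $d\ge3$. For a unitary CFT the following are equivalent.*

1. *It is the theory attached to a conformal net.*
2. *Some binary operation $\rho_{g_1,g_2}$ is bounded as a bilinear map $H\times H\to H$.*
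3. *There is $C$ with $|\langle v_3,\Phi(v_1,p)v_2\rangle|\le C^{1+j_1+j_2+j_3}$ for all unit vectors $v_i\in P_{j_i}H$.*

*The construction is a bijection from conformal nets onto the theories with these properties.*

**Theorem B.** *There is $c>0$, depending only on $d$, such that every theory as in Theorem A satisfies the following. Let $0<\delta\le1$, and let $x_1,\dots,x_n\in\mathbb R^d$ satisfy $|x_i|\le1-\delta$ and $|x_i-x_j|\ge\delta$ for $i\ne j$.*

1. *If each $g_i\mathbb D$ lies in the ball of radius $c\delta^4/n^3$ about $x_i$, then*
$$\|\rho_{g_1,\dots,g_n}(v_1,\dots,v_n)\|\le\|v_1\|\cdots\|v_n\|.$$
2. *If $\lambda^D$ is Hilbert–Schmidt and the radii are smaller by a further factor $\lambda$, then $\rho_{g_1,\dots,g_n}$ is a Hilbert–Schmidt operator $H^{\hat\otimes n}\to H$.*
3. *The bound in Theorem A(3) holds with $c^{-(j_1+j_2+j_3)}$ on the right.*

So $H$ is an algebra over the suboperad generated by $\mathbb{CE}_d(0)$, $\mathbb{CE}_d(1)$ and the small configurations. Under the hypothesis of (2), it is an algebra in Hilbert spaces. By [Mo2, §2.6], the restriction to a suboperad cannot be dropped.

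### 0.2. Hypercontractivity

Let $O_r$ be the double cone of radius $r$, and $\Delta$ the modular operator of $\mathcal A(O_1)$. Write $A^{(r)}\in\mathcal A(O_r)$ for the dilate of $A\in\mathcal A(O_1)$.

**Theorem C.** *Let $d\ge3$ and $\epsilon>0$. There is $c=c(d,\epsilon)>0$ such that every conformal net satisfies*
$$\|e^{-sD}A^{(r)}e^{-sD}\|\le\|\Delta^{1/4}A\Omega\|\qquad(A\in\mathcal A(O_1),\ \ 0<s\le1,\ \ 0<r\le cs^{1+\epsilon}).$$

The right side is a Hilbert space norm, so every vector of $H$ can be inserted in a small disk.

The proof starts from positivity of the energy after conjugation by local unitaries. This gives a gradient estimate, whose integral over all scales converges because $d>2$. The idea goes back to the gradient bounds of constructive field theory [He] and to Buchholz's harmonic analysis of local operators [Bu]. We apply it to the logarithm of a positive local operator and then use Herbst's argument from the theory of logarithmic Sobolev inequalities [Gr, Le]. The identity relating $\Delta^{1/4}$ to dilations is of the type found in [BDL].

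### 0.3. Wightman fields and the bootstrap

Pointlike fields have been obtained from nets in the chiral case [FJ], and in general under energy bounds or phase space conditions [FH, Bo]. In the other direction, Kravchuk, Qiao and Rychkov derived the Wightman axioms from the Euclidean ones for up to four points [KQR]; see also [LM].

Our proof shows that the theories in Theorem A have local Wightman fields, with all $n$-point functions and with polynomial energy bounds. Theorem B(3) says that structure constants either grow faster than every exponential or obey a bound depending only on $d$. We do not decide whether the first alternative occurs, and we do not determine the largest suboperad acting boundedly.

Section 1 fixes the definitions. Section 2 proves Theorem C. Section 3 constructs the CFT of a net and proves Theorem B for it. Section 4 constructs the net of a CFT and completes the proofs.

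## Notations

- $\mathbb D$: the open unit ball of $\mathbb R^d$, where always $d\ge3$.
- $B_{x,r}$: the map $y\mapsto x+ry$, with image $B(x,r)$.
- $\psi(A)=\langle\psi,A\psi\rangle$ and $\omega(A)=\langle\Omega,A\Omega\rangle$.
- $A_g=U(g)AU(g)^{-1}$ and $A(t)=e^{itD}Ae^{-itD}$.
- $C,c$: positive constants that may change from line to line. In Section 2 they depend only on $d$.

## 1. Preliminary

### 1.1. Vacuum representations

Let $G$ be the identity component of the conformal group of the cylinder $\mathcal E=\mathbb R\times S^{d-1}$. A *vacuum representation* is a strongly continuous unitary representation $U$ of $G$ on a separable Hilbert space $H$, with an invariant unit vector $\Omega$. We require that the generator $D$ of time translations be positive, with kernel $\mathbb C\Omega$. We fix one, and write elements of $\mathfrak g_{\mathbb C}$ as operators, so that $Z\in\mathfrak g$ is skew-adjoint. Set
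$$V=\bigcup_EP_EH,\qquad \overline V=\varprojlim P_EH,\qquad H^\infty=\bigcap_k\operatorname{Dom}D^k .$$

The convex cone generated by the adjoint orbit of $iD$ spans $\mathfrak g$, so it has an interior point. Averaging over the adjoint action of $\mathbb R\times SO(d)$ shows that $iD$ is interior. Hence there is a norm on $\mathfrak g$, independent of $U$, with
$$\pm iZ\le|Z|\,D. \tag{1.1}$$
In this situation $H^\infty$ is the space of smooth vectors [NSZ].

Since $\operatorname{ad}D$ has eigenvalues $0,\pm1$, each $Z\in\mathfrak g_{\mathbb C}$ maps $P_EH$ to $P_{E+1}H$ with norm at most $C|Z|(E+1)$. Summing the exponential series gives
$$\|e^ZP_E\|\le e^{C|Z|(E+1)}\qquad(|Z|\le c). \tag{1.2}$$

Embed Minkowski space in $\mathcal E$ with origin $o=(0,p)$, so that the base of $O_1$ is the hemisphere about $p$. Let $\lambda^{\mathsf M}$ be the Minkowski dilations, and put $A^{(\lambda)}=\lambda^{\mathsf M}A\lambda^{-\mathsf M}$. Let $e^{it\mathsf K}$ be the future-directed conformal flow preserving $O_1$, normalized so that $L_{\pm1}=\mathsf K\pm\mathsf M$ satisfy
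$$[L_1,L_{-1}]=2D,\qquad [D,L_{\pm1}]=\mp L_{\pm1}.$$
Put
$$\Delta=e^{-2\pi\mathsf K},\qquad q=2^De^{L_1},\qquad \sigma=e^{-\frac\pi2\operatorname{ad}\mathsf K}.$$
The identity $e^{\pi\mathsf K/2}=e^{L_{-1}}q$ in $SL_2(\mathbb C)$ gives
$$\sigma(Z)=q^{-1}\big(e^{-\operatorname{ad}L_{-1}}Z\big)q,\qquad \sigma(\mathsf M)=D. \tag{1.3}$$

**Lemma 1.1.** *Let $0<\lambda<1$.*

1. *$\lambda^D$ preserves $\operatorname{Dom}\Delta^{-1/4}$, and $\Delta^{-1/4}\lambda^D=\lambda^{\mathsf M}\Delta^{-1/4}$ there.*
2. *If $0<r<\frac{1-\lambda}{1+\lambda}$, then $r^D\Delta^{-1/4}\lambda^D$ extends to a contraction. Its value on $v\in V$ is $r^De^{L_{-1}}q\lambda^Dv$.*

*Proof.* By direct integral decomposition it suffices to treat an irreducible $\mathfrak{sl}_2$-module with lowest weight vector $k_0$ of weight $h>0$. Put $k_z=e^{zL_{-1}}k_0$ for $|z|<1$. Group elements and $r^D$ act by $k_z\mapsto g'(z)^hk_{g(z)}$, with $g$ a Möbius map. A Möbius map sending the closed unit disc into the open one is a product of two automorphisms and a dilation. So the formula defines a contraction for such maps too.

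Continue $e^{it\mathsf K}k_z$ analytically in $t$. For $\operatorname{Re}z<0$ we find that $\Delta^{-1/4}$ acts on $k_z$ by the same formula, with $g=\gamma:z\mapsto\frac{1+z}{1-z}$. These $k_z$ span a dense $\Delta^{it}$-invariant subspace, hence a core.

Now (1) holds because $\lambda^{\mathsf M}$ corresponds to $\gamma\lambda\gamma^{-1}$. For (2), we have $|r\gamma(\lambda z)|<1$ on the closed disc, and $e^{L_{-1}}q$ acts on the Taylor series of $k_z$ as $\gamma$ does. ∎

### 1.2. Conformal nets

**Definition 1.2.** A *diamond* is a $G$-translate of $O_1$. A *conformal net* assigns a von Neumann algebra $\mathcal A(O)$ on $H$ to each diamond. The assignment is isotone and $U$-covariant, spacelike separated diamonds have commuting algebras, and $\Omega$ is cyclic for the algebra they generate.

We use three standard facts [BGL].

- $\Omega$ is cyclic and separating for each $\mathcal A(O)$.
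- The modular operator of $\mathcal A(O_1)$ is $\Delta$.
- $\mathcal A(O)'$ is the algebra of the causal complement of $O$, which is again a diamond (Haag duality).

Let $J$ be the modular conjugation, and put $\xi_A=\Delta^{1/4}A\Omega$ for $A\in\mathcal A(O_1)$. These vectors are dense, and by Lemma 1.1(1),
$$\|\xi_A\|\le\|A\|,\qquad \xi_{A^*}=J\xi_A,\qquad \xi_{A^{(\lambda)}}=\lambda^D\xi_A\quad(0<\lambda\le1). \tag{1.4}$$
In particular $J$ commutes with $D$.

As $\lambda\to0$ we have $\lambda^D\xi_A\to\omega(A)\Omega$, so $A^{(\lambda)}\Omega\to\omega(A)\Omega$ weakly. Since $\mathcal A(O_1)'\Omega$ is dense,
$$A^{(\lambda)}\to\omega(A)1\quad\text{weakly}. \tag{1.5}$$

### 1.3. Unitary CFTs and their disk algebras

Let $x\mapsto x\cdot\mathsf P$ be the $SO(d)$-equivariant linear map $\mathbb R^d\to\mathfrak g_{\mathbb C}$ with $p\cdot\mathsf P=L_{-1}$. The real span of $\mathsf P_\mu,\mathsf P_\mu^*,D$ and $\mathfrak{so}(d)$ is the Lie algebra of $\mathcal G=SO^+(d+1,1)$. This group acts on $\mathbb R^d\cup\{\infty\}$, with $\mathsf P$ generating the translations $t_x$ and $D$ the dilations.

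The stabilizer $SO^+(d,1)$ of $\mathbb D$ is a subgroup of $G$. The stabilizer of $0$ contains $q$ and acts on each $P_EH$. Put $\gamma=t_pq\in\mathcal G$ and $Z_x=e^{-\operatorname{ad}(x\cdot\mathsf P)}Z$. For small $r$,
$$B(p,r)\subset\gamma(r\mathbb D)\subset B(p,3r).$$

An *insertion* is a finite family $\alpha=(v_1,x_1;\dots;v_n,x_n)$ with $v_i\in V$ and distinct $x_i\in\mathbb R^d$. An element $g\in\mathcal G$ acts by $(v,x)\mapsto(t_{-gx}\,g\,t_x\,v,\ gx)$ whenever $gx\ne\infty$.

**Definition 1.3.** A *unitary CFT* is a map $Y$ from insertions to $\overline V$ with the following properties.

- **(C1)** $Y$ is symmetric and multilinear, $Y(\emptyset)=\Omega$ and $Y(v,0)=v$. Each $P_EY$ is real analytic in the points, with values in bounded multilinear maps on each $P_jH$.
- **(C2)** Differentiating in $x_i^\mu$ replaces $v_i$ by $\mathsf P_\mu v_i$. For $Z\in\mathfrak g_{\mathbb C}$, $\ ZY(\alpha)=\sum_iY(\dots;Z_{x_i}v_i,x_i;\dots)$.
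- **(C3)** Let $\alpha$ lie in $|x|<a$ and $\beta$ in $|x|>a$. Then $a^{-D}Y(\alpha)$ lies in $H$ and depends continuously on $\alpha$, and $Y(\beta;\alpha)=\lim_{E\to\infty}Y(\beta;P_EY(\alpha),0)$ in $\overline V$.
- **(C4)** The maps $\phi_v=\Phi(qv,p):V\to\overline V$ satisfy $\phi_v^*=\phi_{Jv}$, for some antiunitary involution $J$ commuting with $D$.

Here (C3) is the convergent operator product expansion, and (C4) gives reflection positivity. By (C2), $Y(t_y\alpha)=e^{y\cdot\mathsf P}Y(\alpha)$, so (C3) holds about any centre. Also $\Phi(v,hx)=h\Phi(h^{-1}v,x)h^{-1}$ for $h\in\mathbb R_+\times SO(d)$.

Following [Mo2], $\mathbb{CE}_d(n)$ is the set of $(g_1,\dots,g_n)\in\mathcal G^n$ such that the balls $g_i\mathbb D$ lie in $\mathbb D$ and have disjoint closures. Let $\mathscr A\subset H$ be the span of the $Y(\alpha)$ with $\alpha$ in $\mathbb D$. It contains $V$.

**Proposition 1.4.** *The formula*
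$$\rho_{g_1,\dots,g_n}\big(Y(\alpha_1),\dots,Y(\alpha_n)\big)=Y(g_1\alpha_1;\dots;g_n\alpha_n)$$
*makes $\mathscr A$ a $\mathbb{CE}_d$-algebra. The subgroup $SO^+(d,1)$ acts by $U$, dilations act by $r^D$, and all of $\mathbb{CE}_d(1)$ acts by contractions.*

*Proof.* By (C2), $\frac{d}{dt}Y(e^{tZ}\alpha)=ZY(e^{tZ}\alpha)$. So $S(\alpha)=\langle\Omega,Y(\alpha)\rangle$ satisfies $S(g\alpha)=S(\alpha)$; the set of admissible $g$ is connected.

Let $\alpha$ be a linear combination of insertions in $\mathbb D$ with $Y(\alpha)=0$. By (C3), $S(\beta;\alpha)=0$ for distant $\beta$, and by analyticity for all $\beta$. Hence $S(w,y;\beta;g\alpha)=0$ for all $w,y,\beta$. For large $y$, (C3) and (C4) identify this number with $\langle e^{y\cdot\mathsf P/|y|^2}w',Y(\beta;g\alpha)\rangle$, where $w'$ runs over $V$ as $w$ does. Letting $y\to\infty$ with $w'$ fixed gives $Y(\beta;g\alpha)=0$. So $\rho$ is well defined, and the operad axioms are then clear.

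For $Z\in\mathfrak{so}(d,1)$, the space $V$ is a core, so the differential equation gives $Y(e^{tZ}\alpha)=e^{tZ}Y(\alpha)$. An element of $\mathbb{CE}_d(1)$ with relatively compact image is a product of a dilation and two elements of $SO^+(d,1)$. The other elements are limits of these. ∎

Consequently the norm of an operation, as a multilinear map, depends only on its balls. It does not increase when the balls shrink, or when the configuration is moved by an element of $\mathbb{CE}_d(1)$. We call this *monotonicity*. For embeddings $B_{x_i,r_i}$, (C3) shows that the norm can be computed on $V$.

**Lemma 1.5.** *Let $r$ be small compared with $\min(s,1)$. Suppose $\|e^{-sD}\phi_{r^Dv}e^{-sD}\|\le\nu\|v\|$ for $v\in V$. Then the binary operation with balls $e^{-s}B(p,r)$ and $e^{-2s}\mathbb D$ has norm at most $\nu$.*

*Proof.* The operation sends $(v,w)$ to $e^{-sD}\Phi(r^Dv,p)e^{-sD}w$. Moreover $\Phi(r^Dv,p)=\phi_{r^D\rho_kv}$, where $k=r^{-1}q^{-1}r\in\mathbb{CE}_d(1)$. ∎

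## 2. Hypercontractivity of conformal nets

In this section we prove Theorem C. Throughout, $0<\ell\le1$ and $\Lambda=\log(e/\ell)$. A bounded operator $A$ is *smooth* if $g\mapsto A_g$ is smooth in norm. Smooth operators preserve $H^\infty$ and are closed under holomorphic functional calculus.

### 2.1. A Hardy inequality for local operators

**Lemma 2.1.** *Let $A=A^*\in\mathcal A(O_{2\ell})$ be smooth, with $\|[A,[Z,A]]\|\le\Gamma|Z|$ for all $Z\in\mathfrak g$. Then every unit vector $\psi\in H^\infty$ satisfies*
$$|\psi(A)-\omega(A)|^2\le C\,\Gamma\ell^2\Lambda\,\psi(D).$$

*Proof.* For $\mathbf x\in\mathbb R^{d-1}$ with $|\mathbf x|\le1$, and $0<\lambda\le1$, let $A_{\mathbf x,\lambda}$ be the spatial translate of $A^{(\lambda)}$ by $\mathbf x$. Then $\|[A_{\mathbf x,\lambda},[Z,A_{\mathbf x,\lambda}]]\|\le C\Gamma|Z|/\lambda$.

Take points $\mathbf x_j$ at mutual distance at least $5\lambda\ell$, real numbers $a_j$, and put $S=\sum a_jA_{\mathbf x_j,\lambda}$. By locality,
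$$\|[S,[Z,S]]\|\le C\Gamma|Z|\lambda^{-1}\sum a_j^2 .$$
If $-iZ\ge0$, the function $F(t)=\langle e^{-itS}\psi,-iZe^{-itS}\psi\rangle$ is nonnegative. Hence $F'(0)^2\le2F(0)\sup|F''|$, which gives
$$|\psi([Z,S])|^2\le2|Z|\,\psi(D)\,\|[S,[Z,S]]\|.$$
By (1.1), such $Z$ span $\mathfrak g$.

Put $f(\mathbf x,\lambda)=\sup_{|Z|\le1}|\psi([Z,A_{\mathbf x,\lambda}])|$ and $b=\Gamma\psi(D)$. Optimizing the $a_j$ gives $\sum_jf(\mathbf x_j,\lambda)^2\le Cb/\lambda$. Use first a single point, and then all translates of a lattice of mesh $5\lambda\ell$. This yields
$$f^2\le Cb/\lambda,\qquad \int_{|\mathbf x|\le1}f^2\,d\mathbf x\le Cb\,\ell^{d-1}\lambda^{d-2}.$$

The function $u(\mathbf x,\lambda)=\psi(A_{\mathbf x,\lambda})$ satisfies $|\nabla_{\mathbf x} u|+|\lambda\partial_\lambda u|\le Cf$. Let $\bar u(\lambda)$ be its mean over $|\mathbf x|\le1$. Integration along rays gives
$$|u(0,1)-\bar u(1)|\le C\int_{|\mathbf x|\le1} f(\mathbf x,1)\,|\mathbf x|^{2-d}\,d\mathbf x\le C\ell\sqrt{b\Lambda}.$$
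Here we used the pointwise bound on $|\mathbf x|\le\ell$ and the Cauchy–Schwarz inequality on the rest. Finally $\bar u(\lambda)\to\omega(A)$ as $\lambda\to0$ by (1.5), so
$$|\bar u(1)-\omega(A)|\le C\sqrt{b\,\ell^{d-1}}\int_0^1\lambda^{(d-2)/2}\,\frac{d\lambda}\lambda\le C\ell\sqrt b.\qquad∎$$

The last integral is the place where $d>2$ is essential.

### 2.2. Rare events

**Lemma 2.2.** *Let $N$ be smooth, positive and invertible, with $\pm[Z,N]\le b|Z|N$ for $Z\in\mathfrak g$. Put $A=\log N$. Then*
$$\|[A,[Z,A]]\|\le Cb|Z|,\qquad \|\operatorname{Re}(N^aDN^{-a})-D\|\le Ca^2b\quad(0<a\le\tfrac14).$$

*Proof.* The operator $W=N^{-1/2}[Z,N]N^{-1/2}$ has norm at most $b|Z|$. By Duhamel's formula,
$$W=\frac{\sinh(\operatorname{ad}A/2)}{\operatorname{ad}A/2}\,[Z,A].$$
Up to a phase, the two operators in the statement are therefore $f(\operatorname{ad}A)W$ with
$$f(x)=\frac{x^2}{2\sinh(x/2)}\qquad\text{and}\qquad f(x)=\frac{\cosh ax-1}{2\sinh(x/2)},$$
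where $Z=iD$ in the second case.

For a Schwartz function $f$ we have $f(\operatorname{ad}A)W=\int\hat f(t)e^{itA}We^{-itA}dt$. The first $f$ is Schwartz. The second, divided by $a^2$, stays bounded in the Schwartz space. ∎

**Proposition 2.3.** *Let $s=\ell\sqrt\Lambda$ and $\theta=c/\sqrt\Lambda$. For $X\in\mathcal A(O_\ell)$,*
$$\|Xe^{-sD}\|\le C\|X\Omega\|^\theta\|X\|^{1-\theta}.$$

*Proof.* We may assume $\|X\|\le1$ and $\|X\Omega\|^2\le e^{-m}$ for an integer $m\ge4$. We must show $\|Xe^{-sD}\|\le Ce^{-cm/\sqrt\Lambda}$.

*Step 1: a positive operator.* Choose a bump function $0\le\chi\le1$ on $G$, equal to $1$ on $\exp\{|Z|\le c_0\ell\}$ and supported in $\exp\{|Z|\le2c_0\ell\}$, with derivatives at most $C/\ell$. Take $c_0$ so small that its support maps $O_\ell$ into $O_{2\ell}$. Put
$$w=\chi^m\Big/\int\chi^m,\qquad N=e^{-m}+\int w(g)\,(X^*X)_g\,dg\in\mathcal A(O_{2\ell}).$$
Since $\chi^{m-1}\le e\chi^m+e^{1-m}$, Lemma 2.2 applies with $b=Cm/\ell$. By Jensen's inequality, $\omega(\log N)\le1-m$.

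*Step 2: Herbst's argument.* Put $a=c_1/\sqrt\Lambda$, $E=c_1^2m/(\ell\Lambda)$ and $\mu=\|P_EN^{2a}P_E\|$. Choose a unit vector $\psi\in P_EH$ with $P_EN^{2a}\psi=\mu\psi$. If $\mu$ is not an eigenvalue, use approximate eigenvectors; the errors vanish in the limit.

Let $\psi'=N^a\psi/\sqrt\mu$. Then
$$\operatorname{Re}\psi'(N^aDN^{-a})=\mu^{-1}\operatorname{Re}\langle N^{2a}\psi,D\psi\rangle=\psi(D)\le E.$$
By Lemma 2.2, $\psi'(D)\le E+Ca^2m/\ell$. Lemma 2.1 with $\Gamma=Cm/\ell$ now gives
$$\psi'(\log N)\le1-m+C\sqrt{m\ell\Lambda E+a^2\Lambda m^2}\le-m/2,$$
provided $c_1$ is small. The function $t\mapsto\log\psi(N^t)$ is convex and vanishes at $0$. Hence $\log\mu\le2a\,\psi'(\log N)\le-am$.

As $N-e^{-m}\le N^{2a}$, every unit vector $\psi\in P_EH$ satisfies
$$\int w(g)\,\|XU(g)^{-1}\psi\|^2dg\le e^{-am}.$$

*Step 3: removing the average.* Let $E'\le E$, and let $\psi\in P_{E'}H$ be a unit vector. Use polar coordinates and Chebyshev's inequality. They give a unit $Z\in\mathfrak g$ such that $\|Xe^{tZ}\psi\|^2\le Ce^{-am}$ on half of the interval $[c_0\ell/2,c_0\ell]$, in the sense of length.

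By (1.2), $z\mapsto Xe^{zZ}\psi$ is holomorphic on $|z|<2c_0\ell$ and bounded there by $Ce^{C\ell E'}$. The two-constants theorem gives $\|X\psi\|\le Ce^{-cam+C\ell E'}$. Take $E'=c_2m/(\ell\Lambda)$ with $c_2$ small, and use $\|Xe^{-sD}\|\le\|XP_{E'}\|+e^{-sE'}$. ∎

We need a version in terms of $\xi_A$. The constant in $\theta=c/\sqrt\Lambda$ may decrease.

**Lemma 2.4.** *For $A\in\mathcal A(O_1)$,*
$$\|e^{-sD}A^{(\ell/4)}e^{-sD}\|\le C\|\xi_A\|^\theta\|A\|^{1-\theta}.$$

*Proof.* Let $\|A\|\le1$, $\|\xi_A\|\le e^{-R}$ with $R\ge1$, and $X=A^{(\ell/4)}$. By Lemma 1.1(2), $\|e^{-\ell D}X\Omega\|\le e^{-R}$.

Let $\nu$ be the centred Gaussian measure of variance $\ell^2/R$, and put $X'=\int X(t)\,d\nu(t)$. Then
$$\|X'\Omega\|=\|e^{-\ell^2D^2/2R}X\Omega\|\le e^{R/2}\|e^{-\ell D}X\Omega\|\le e^{-R/2}.$$
The part of the integral with $|t|\le c\ell$ lies in $\mathcal A(O_\ell)$, and the rest has norm at most $Ce^{-cR}$. So Proposition 2.3 gives $\|X'e^{-sD}\|\le Ce^{-c\theta R}$.

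Inverting the Gaussian smoothing, we have $P_EXP_E=\int e^{yD}P_EX'P_Ee^{-yD}\,d\nu(y)$. Therefore
$$\|e^{-sD}Xe^{-sD}\|\le Ce^{\ell^2E^2/2R+sE-c\theta R}+2e^{-sE}.$$
Take $sE$ to be a small multiple of $\theta R$. ∎

### 2.3. Approximation by bounded operators

**Lemma 2.5.** *There are $\kappa>0$ and $t_0\ge1$, depending only on $d$, with the following property. For $\|\eta\|\le1$, $t\ge t_0$ and $n\ge1$ there is $A\in\mathcal A(O_1)$ with*
$$\|A\|\le nt,\qquad \|e^{-nD}\eta-\xi_A\|\le t^{-n\kappa}.$$

*Proof.* Put $\mathcal M=\mathcal A(O_1)$.

*Step 1.* Suppose $\|\zeta\|\le1$ and $|\langle\zeta,A\Omega\rangle|\le\varepsilon\|A\|$ for all $A\in\mathcal M$. We claim $\|e^{-D}\zeta\|\le C\varepsilon^c$.

Let $\varphi$ be the functional of $\zeta$ on $\mathcal M'$. Its representative in the natural cone is $\zeta_+=u\zeta$, for a partial isometry $u\in\mathcal M$. So $\langle\zeta_+,\Omega\rangle\le\varepsilon$. The Powers–Størmer inequality [Ta, Theorem IX.1.2] gives, on $\mathcal M'$,
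$$\|\varphi-\omega\|\ge\|\zeta_+-\Omega\|^2\ge\|\zeta\|^2+1-2\varepsilon .$$
Hence the support $Q\in\mathcal M'$ of $(\varphi-\omega)_+$ satisfies $\|Q\Omega\|^2+\|(1-Q)\zeta\|^2\le\varepsilon$.

By Haag duality $\mathcal M'$ is a rotated copy of $\mathcal M$. Proposition 2.3 with $\ell=1$ gives $\|e^{-D}Q\|\le C\varepsilon^c$, and the claim follows.

*Step 2.* The same conclusion holds if instead $|\langle\zeta,\xi_A\rangle|\le\varepsilon\|A\|$.

Take $\chi\in C_c^\infty([-2,2])$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $R\ge1$ we can write $\chi(\mathsf K/R)\Delta^{-1/4}=\int h(t)\Delta^{it}dt$ with $\|h\|_1\le Ce^{4R}$. As $\Delta^{it}$ normalizes $\mathcal M$, Step 1 applies to $\chi(\mathsf K/R)\zeta$ with $Ce^{4R}\varepsilon$ in place of $\varepsilon$.

By (1.2), the operators $e^{\pm c\mathsf K}e^{-D}$ are bounded, so $\|e^{-D}(1-\chi(\mathsf K/R))\|\le Ce^{-cR}$. Choose $e^{4R}=\varepsilon^{-1/2}$.

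*Step 3.* By the Hahn–Banach theorem and Step 2, the distance from $e^{-D}\eta$ to $\{\xi_A:\|A\|\le t\}$ is at most $\sup_{0\le\varepsilon\le1}(C\varepsilon^c-t\varepsilon)$. For large $t$ this is less than $t^{-\kappa}$, which is the case $n=1$.

For the induction step, apply this case to the normalized error, and use $e^{-D}\xi_A=\xi_{A^{(1/e)}}$. ∎

### 2.4. Proof of Theorem C

Put $T(A)=e^{-sD}A^{(\ell/4)}e^{-sD}$ with $s=\ell\sqrt\Lambda$, and $n=\lceil2/(\kappa\theta)\rceil\le C\sqrt\Lambda$. Let $\|\xi_A\|\le1$. Lemma 2.5 provides $A_j$ with
$$\|A_j\|\le2^jnt_0,\qquad \|e^{-nD}\xi_A-\xi_{A_j}\|\le2^{-jn\kappa}.$$
By Lemma 2.4, $\|T(A_{j+1}-A_j)\|\le Cn2^{-j}$ and $T(A_j)\to T(A^{(e^{-n})})$. Hence
$$\|e^{-sD}A^{(r)}e^{-sD}\|\le C\sqrt\Lambda\,\|\xi_A\|\qquad\text{for } r=\ell e^{-n}/4 .$$
By (1.4), the same holds for all smaller $r$.

The constants do not depend on the net. Apply the inequality to $A^{\otimes m}$ in the net $\mathcal A^{\otimes m}$, take $m$-th roots and let $m\to\infty$. This replaces $C\sqrt\Lambda$ by $1$.

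Finally, $\ell e^{-n}/4\ge c(d,\epsilon)\,s^{1+\epsilon}$, and every $s\in(0,1]$ arises from some $\ell$. ∎

## 3. The conformal field theory of a net

In this section $\mathcal A$ is a conformal net. We construct its fields and their products, and prove Theorem B for the resulting theory.

### 3.1. Local fields

For $r\le cs^{1+\epsilon}$, the map $\xi_A\mapsto e^{-sD}A^{(r)}e^{-sD}$ extends to a contraction $H\to B(H)$. By (1.4) these maps are compatible. They define, for each $v\in V$, a linear map $\phi_v:V\to\overline V$ with
$$\|e^{-sD}\phi_ve^{-sD}\|\le\|r^{-D}v\|. \tag{3.1}$$
For fixed $s$ and $r$, the operator $e^{-sD}\phi_ve^{-sD}$ makes sense for all $v\in r^DH$, and $\phi_{\xi_X}=X$ for $X\in\mathcal A(O_r)$.

Put $\|T\|_k=\sup_{0<s\le1}s^k\|e^{-sD}Te^{-sD}\|$.

**Proposition 3.1.** *Let $v\in P_jH$.*

1. *$\phi_v^*=\phi_{Jv}$ and $\phi_v\Omega=e^{L_{-1}}qv$.*
2. *$[Z,\phi_v]=\phi_{\sigma(Z)v}$ for $Z\in\mathfrak g_{\mathbb C}$.*
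3. *There are $k=k(j)$ and $X_r\in\mathcal A(O_r)$ such that $\|\phi_v\|_k\le C\|v\|$ and $\|X_r-\phi_v\|_k\to0$ as $r\to0$.*

*Proof.* (1) follows from (1.4) and Lemma 1.1(2).

(2) Let $X\in\mathcal A(O_{r/2})$ be smooth and $w\in V$. For real $t$,
$$\langle w,e^{it\mathsf K}[Z,X]\Omega\rangle=\langle w,(e^{it\operatorname{ad}\mathsf K}Z)e^{it\mathsf K}X\Omega\rangle.$$
Continuation to $t=i\pi/2$ gives $\xi_{[Z,X]}=\sigma(Z)\xi_X$. So (2) holds for $v=\xi_X$. The matrix elements of both sides are continuous in $(r/2)^{-D}v$, and the vectors $(r/2)^{-D}\xi_X$ are dense.

(3) The first bound is (3.1). Apply Lemma 2.5 with $n=1$ to a multiple of $(r/e)^{-D}v$. For small $r$ we obtain $A$ with $\|\xi_A-r^{-D}v\|\le r$ and $\|A\|\le r^{-N}$, where $N$ depends only on $j$ and $d$. Put $X_r=A^{(r)}$.

For $s\ge r^{1/3}$, (3.1) gives $\|e^{-sD}(X_r-\phi_v)e^{-sD}\|\le r$. For $s\le r^{1/3}$, this norm is at most $r^{-N}+Cs^{-2j}$, which is at most $Crs^{-k}$ for large $k$. ∎

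### 3.2. Products of fields

Put $\Phi(v,p)=\phi_{q^{-1}v}$. By (1.3), $[Z,\Phi(v,p)]=\Phi(Z_pv,p)$. In particular $\Phi(\cdot,p)$ is $SO(d-1)$-equivariant. So we may define
$$\Phi(v,hp)=h\Phi(h^{-1}v,p)h^{-1}\qquad(h\in\mathbb R_+\times SO(d)).$$
Conjugating by $h$, and differentiating in $h$, we get
$$[Z,\Phi(v,x)]=\Phi(Z_xv,x),\qquad \partial_\mu\Phi(v,x)=\Phi(\mathsf P_\mu v,x),\qquad \Phi(v,x)\Omega=e^{x\cdot\mathsf P}v. \tag{3.2}$$

Let $\beta$ be an insertion in the shell $a<|x|<b$, with $|x_1|>\dots>|x_n|$. Set
$$T_{a,b}(\beta)=b^{-D}\Phi(v_1,x_1)\cdots\Phi(v_n,x_n)a^D .$$
By (3.1) and (1.2), this is a bounded operator and is real analytic in the points.

**Lemma 3.2.** *$T_{a,b}$ extends to a symmetric, strongly continuous function of all insertions in the shell.*

*Proof.* Write $x_i=e^{\tau_i}R_ip$ with $R_i\in SO(d)$, and fix a configuration $(\tau^0,R^0)$ of distinct points. Take $X_i\in\mathcal A(O_r)$ with $r$ small, complex $\tau$ near $\tau^0$, and $R$ near $R^0$. Put
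$$F(\tau,R)=b^{-D}\prod_i e^{\tau_iD}(X_i)_{R_i}e^{-\tau_iD}\ a^D,$$
with the factors ordered by decreasing $\operatorname{Re}\tau_i$.

If two real parts coincide, then $R_i^0p\ne R_j^0p$. The two factors are then spacelike separated, and commute. So $F$ is strongly continuous. It is holomorphic in $\tau$ off finitely many real hyperplanes, and hence everywhere by Morera's theorem.

Off these hyperplanes,
$$\|F\|\le C\prod_i\|X_i\|_k\prod_{i<j}|\operatorname{Re}(\tau_i-\tau_j)|^{-nk}.$$
The logarithm of the right side is locally integrable, and $\log\|F\|$ is plurisubharmonic in $\tau$. The sub-mean value inequality gives $\|F\|\le C'\prod\|X_i\|_k$ on a smaller neighbourhood, with $C'$ independent of the $X_i$.

By Proposition 3.1(3) we may let each $X_i$ tend to a field $\phi_{u_i}$. The limit is uniform, and is a bounded multilinear function of $u_i\in P_jH$. ∎

**Theorem 3.3.** *The formula $Y(\beta)=b^DT_{a,b}(\beta)\Omega$ extends by continuity to a unitary CFT.*

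*Proof.* Since $\Phi(v,x)\Omega=e^{x\cdot\mathsf P}v$, the function $Y$ extends continuously to configurations containing $0$. In the situation of (C3),
$$b^{-D}Y(\beta;\alpha)=T_{a,b}(\beta)\,a^{-D}Y(\alpha)$$
for large $b$. This proves (C3).

By (3.2), (C2) holds when the radii are distinct and nonzero. The derivatives it prescribes are continuous everywhere. So $Y$ is $C^1$ and (C2) holds everywhere.

It follows that $Y(\alpha)=e^{-y\cdot\mathsf P}Y(t_y\alpha)$. For generic $y$ the points of $t_y\alpha$ have distinct nonzero radii, which gives the analyticity in (C1). Finally, (C4) is Proposition 3.1(1). ∎

### 3.3. Proof of Theorem B for the theory of a net

By (3.1) and Lemma 1.5, the binary operation with balls $e^{-s}B(p,cs^{3/2})$ and $e^{-2s}\mathbb D$ is a contraction for $s\le1$.

(1) Choose $y$ uniformly at random in $B(0,\delta/4)$. For a pair $i\ne j$, the condition $\big||x_i-y|-|x_j-y|\big|\le2s$ confines $y$ to a slab of width at most $8s/\delta$. It therefore has probability at most $Cs/\delta^2$.

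Take $s=c\delta^2/n^2$. With positive probability, the numbers $\log|x_i-y|$ are $2s$-separated and all $|x_i-y|\ge c\delta$. For such $y$, the shells
$$e^{-s}|x_i-y|<|x-y|<e^s|x_i-y|$$
are disjoint and lie in $\mathbb D$.

Now compose $n$ rotated copies of the binary contraction above, one for each shell, with elements of $\mathbb{CE}_d(1)$ in between. Insert $\Omega$ in the innermost ball. The result is a contractive operation whose $i$-th ball has centre $x_i$ and radius at least $c\delta s^{3/2}\ge c\delta^4/n^3$. Monotonicity gives (1).

(2) For an orthonormal basis $(e_i)$, part (1) gives
$$\sum\|\rho(\lambda^De_{i_1},\dots,\lambda^De_{i_n})\|^2\le(\operatorname{tr}\lambda^{2D})^n .$$

(3) By monotonicity, for a small $\lambda$ depending only on $d$, the operation
$$\rho_{B_{\lambda p,\lambda^2},\,B_{0,\lambda^2}}(v_1,v_2)=\lambda^D\Phi(\lambda^Dv_1,p)\lambda^Dv_2 \tag{3.3}$$
is a contraction. ∎

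## 4. The net of a conformal field theory

In this section we prove the converse. Let $Y$ be a unitary CFT with a bounded binary operation, of norm $C_0$. By (C2) and (1.3), the fields $\phi_v$ again satisfy Proposition 3.1(1) and (2). Constants may now depend on $Y$.

By monotonicity, there is $\varepsilon_0>0$ such that the operation with balls $B(x_1,r_1)$, $B(x_2,r_2)$ has norm at most $C_0$ whenever
$$|x_i|\le\tfrac12,\qquad |x_1-x_2|\le\varepsilon_0,\qquad r_i\le\varepsilon_0|x_1-x_2|. \tag{4.1}$$

### 4.1. From exponential to polynomial bounds

**Proposition 4.1.** *For each $j$ there is $k$ such that $\|\phi_v\|_k\le C\|v\|$ for $v\in P_jH$.*

*Proof.* Put
$$\nu(s,t;r)=\sup\big\{\|e^{-sD}\phi_{r^Dv}e^{-tD}\|:\ v\in V,\ \|v\|\le1\big\}.$$
By (4.1), $\nu(s_0,s_0;r_0)<\infty$ for some large $s_0$ and small $r_0$. By (C4), $\nu$ is symmetric in $s$ and $t$. The three-lines theorem then gives
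$$\nu(s,s;r)\le\nu(t,2s-t;r)\qquad(0<t\le s).$$

Let $r'$ be small compared with $\min(s,1)$. Put $t=\varepsilon r'$ and $r=\varepsilon^2r'$, with $\varepsilon$ small compared with $\varepsilon_0$. Let $X=e^{-tD}\phi_{r^Dv}e^{-(2s-t)D}$, and consider the one-point insertions
$$\alpha_-=e^{-t}\gamma r\cdot(v,0),\qquad \alpha_+=e^{t}\gamma r\cdot(Jv,0).$$
By (C3) and (C4), for $w\in V$,
$$\|Xw\|^2=\big\langle w,\ e^{-2sD}\,Y(\alpha_+;\alpha_-;e^{-2sD}w,0)\big\rangle .$$

The two balls $e^{\pm t}\gamma(r\mathbb D)$ lie in $B(p,r')$. After applying $B_{p,r'}^{-1}$, they are contained in a pair of balls satisfying (4.1). So $(\alpha_+;\alpha_-)=B_{p,r'}\,\alpha$ with $\|Y(\alpha)\|\le C_0\|v\|^2$.

The vector on the right is thus the binary operation of Lemma 1.5, with parameters $2s$ and $r'$, applied to $(Y(\alpha),w)$. Hence
$$\nu(s,s;\varepsilon^2r')^2\le C_0\,\nu(2s,2s;r').$$
By induction, $\nu(2^{-m}s_0,2^{-m}s_0;\varepsilon^{2m}r_0)$ is bounded in $m$. Since $\|r^{-D}v\|\le r^{-j}\|v\|$, the proposition follows. ∎

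### 4.2. Smeared fields and locality

The Lie algebra of the stabilizer of $o$ in $G$ is spanned by eigenvectors of $\operatorname{ad}\mathsf M$ with eigenvalues $0$ and $-1$. By (1.3), its image under $\sigma$ preserves $P_jH$. This stabilizer is connected. So for $v\in P_jH$ and $go=(t,x)\in\mathcal E$ we have, as forms on $H^\infty$,
$$U(g)\phi_vU(g)^{-1}=e^{itD}\Phi(u,x)e^{-itD},$$
with $u\in P_jH$ smooth in $g$ and linear in $v$.

For $F\in C_c^\infty(G,P_jH)$ put
$$\phi(F)=\int U(g)\,\phi_{F(g)}\,U(g)^{-1}dg .$$
We say that $\phi(F)$ is *localized* in $(\operatorname{supp}F)\,o\subset\mathcal E$.

Commutators with $D$ differentiate $F$. So all $(\operatorname{ad}D)^n\phi(F)$ have finite norm $\|\cdot\|_k$, with the same $k$. Decomposing into spectral blocks of $D$ of unit length, we see that $\phi(F)$ maps $\operatorname{Dom}D^{a+k+2}$ continuously to $\operatorname{Dom}D^a$ for all $a\ge0$. In particular it preserves $H^\infty$.

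**Proposition 4.2.** *Smeared fields with spacelike separated localization commute on $H^\infty$.*

*Proof.* Fix $u,v,w,w'\in V$. For unit vectors $x\ne y$, consider
$$f(\tau)=\langle w',Y(e^{\tau D}u,e^\tau x;\,v,y;\,w,0)\rangle .$$
For $\tau>0$ and for $\tau<0$, (C3) expresses $f$ through the two orderings of $e^{\tau D}\Phi(u,x)e^{-\tau D}$ and $\Phi(v,y)$. By Proposition 4.1, these expressions are holomorphic in the right and left half-planes respectively. Their distributional boundary values at $\tau=it$ are the two orderings of the fields at $(t,x)$ and $(0,y)$.

We show that $f$ is holomorphic in a disc about $0$ that does not depend on $u,v,w,w'$. Put $\eta(z)=Y(u,z;v,0)$. By (4.1), there is a fixed $r_1$ such that $\langle w',\Phi(\eta,y)w\rangle$ is a continuous linear function of $r_1^{-D}\eta$. By (C3), $f(\tau)$ is its value at $\eta(e^\tau x-y)$, with $u$ replaced by $e^{\tau D}u$.

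Now $\eta(hp)=hY(h^{-1}u,p;h^{-1}v,0)$ for $h\in\mathbb R_+\times SO(d)$, and $2^{-D}Y(\cdot,p;\cdot,0)$ takes values in $H$. By (1.2) we may complexify $h$. So $r_1^{-D}\eta(z)$ extends holomorphically to a fixed complex neighbourhood of the shell $r_1/20\le|z|\le r_1/5$. This proves the claim for $|x-y|$ near $r_1/10$.

Thus all fields commute near one spacelike pair of points. As $G$ acts transitively on spacelike pairs, a partition of unity finishes the proof. ∎

### 4.3. Local algebras

For linear energy bounds, the passage from fields to commuting bounded operators is classical [DF]. For polynomial bounds we use a time average of the square of the field, and a regularization in the style of Friedrichs.

Let $T=\phi(F)$. Let $w(t)$ be a positive multiple of $\exp(-1/(\varepsilon^2-t^2))$ for $|t|<\varepsilon$, and zero otherwise. On $H^\infty$ put
$$N=\int w(t)\,(T^*T)(t)\,dt,\qquad \bar T=\int w(t)\,T(t)\,dt .$$
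By the Cauchy–Schwarz inequality, $\bar T^*\bar T\le\|w\|_1N$.

**Lemma 4.3.** *$1+N$ is a bijection of $H^\infty$.*

*Proof.* Choose $k\ge1$ such that $T^*T$ and $N$ have order at most $k$ in the scale of spaces $\operatorname{Dom}D^a$. For $E\ge2$ put
$$A_E=1+N+(D/E)^{2k}.$$
This operator is self-adjoint on $\operatorname{Dom}D^{2k}$ and at least $1$. Its inverse preserves $H^\infty$, because $N$ has lower order.

The derivatives of $w$ satisfy $|w^{(n)}|\le C_nw\,(1+|\log w|)^{2n}$. Hence
$$|w^{(n)}|\le C_n\big((\log E)^{2n}w+E^{-2k}\big).$$
It follows that $\pm(i\operatorname{ad}D)^nA_E\le C_n(\log E)^{2n}A_E$.

Expand $(\operatorname{ad}D)^n(A_E^{-1})$ by the Leibniz rule. Its norm is at most $C_n(\log E)^{2n}$. So $A_E^{-1}$ has norm at most $C_n(\log E)^{2n}$ as an operator on $\operatorname{Dom}D^n$.

By the resolvent identity,
$$A_{2E}^{-1}-A_E^{-1}=(1-2^{-2k})E^{-2k}A_{2E}^{-1}D^{2k}A_E^{-1}.$$
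For $\psi\in H^\infty$, the vectors $A_{2^m}^{-1}\psi$ therefore converge in $H^\infty$, to a solution of $(1+N)\zeta=\psi$. Injectivity follows from $N\ge0$. ∎

Thus $\bar T(1+N)^{-1}$ is bounded, and both it and its adjoint preserve $H^\infty$. Let $\mathcal C(O)$ be the unital $*$-algebra generated by all $G$-conjugates of such operators for which the conjugated fields $T(t)$, $|t|\le\varepsilon$, are localized in $O$. Put $\mathcal B(O)=\mathcal C(O)''$.

**Proposition 4.4.** *$\mathcal B$ is a conformal net.*

*Proof.* Isotony and covariance hold by construction.

An operator on $H^\infty$ that commutes with $N$ also commutes with $(1+N)^{-1}$. By Proposition 4.2, $\mathcal C(O)$ therefore commutes with all fields localized spacelike to $O$. By the same argument it commutes with $\mathcal C(O_*)$ for every diamond $O_*$ spacelike to $O$.

As $a\to0$, the vectors $\bar T(1+aN)^{-1}\Omega$ stay bounded and converge weakly to $\bar T\Omega$. As $\varepsilon\to0$, $\bar T\Omega/\|w\|_1\to T\Omega$. So the cyclic subspace of $\Omega$ contains every $\phi(F)\Omega$.

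This subspace is $U$-invariant, so it contains $P_E\phi_v\Omega=P_Ee^{L_{-1}}qv$ for all $v\in V$. These vectors exhaust $P_EH$. ∎

### 4.4. Proof of Theorems A and B

Conditions (2) and (3) of Theorem A are equivalent. Indeed, by monotonicity, (2) implies that (3.3) is bounded for small $\lambda$, which gives (3). Conversely, (3) bounds (3.3) for $\lambda<1/C$, by summing three geometric series.

Section 3.3 shows that (1) implies (2). It remains to show that our two constructions are inverse to each other.

*Start from a net $\mathcal A$.* Let $X\in\mathcal A(O)'$. Average $X_g$ against a smooth function supported near $1\in G$. The result preserves $H^\infty$, as does its adjoint, and it commutes with the algebra of a slightly smaller diamond.

By Proposition 3.1(3), it commutes with the fields localized in that smaller diamond, and so with the corresponding generators of $\mathcal C(O)$. Removing the average gives $X\in\mathcal B(O)'$. Thus $\mathcal B(O)\subset\mathcal A(O)$, and Haag duality for both nets gives equality.

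*Start from a CFT $Y$ satisfying (2).* Let $\phi'_v$ be the fields of the net $\mathcal B$. Then $\phi(F)\Omega=\phi'(F)\Omega$, since both fields send $\Omega$ to $e^{L_{-1}}qv$.

Let $O$ be spacelike to the localization of $F$. Both $\phi(F)$ and $\phi'(F)$ commute with $\mathcal C(O)$; for $\phi'$ this follows from Proposition 3.1(3). So they agree on the dense subspace $\mathcal C(O)\Omega$. Their adjoints are defined on $H^\infty$, so they are equal.

Hence $\phi_v=\phi'_v$. By (C3), the fields determine $Y$ on radially ordered insertions, and by (C1) everywhere. So $Y$ is the theory attached to $\mathcal B$.

This proves Theorem A. Theorem B now follows from Section 3.3. ∎
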